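# Small-amplitude horseshoes in Kuramoto-Sivashinsky dynamics at all large system sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without computer assistance, that the unforced one-dimensional Kuramoto-Sivashinsky system is chaotic in its antisymmetric subspace at every sufficiently large system size. It has topological horseshoes on any prescribed number of symbols, and their amplitude tends to zero as the system grows. The patterns consist of a weak front that exchanges signals with two wall layers. We reduce this exchange to a complex delay equation, whose pulses approximately obey the one-dimensional return map $h\mapsto m h^{-1/2}e^{h}$.

Hopf proposed that turbulence be understood as deterministic motion among unstable patterns [1]. The Kuramoto-Sivashinsky (KS) equation is the usual testing ground for this idea. Christiansen, Cvitanović and Putkaradze [2] found numerically a return map near the onset of chaos. At system size $L=38.5$, Lan and Cvitanović [3] found several horseshoe repellers with approximate one-dimensional return maps, and orbits that jump between them. They asked how much of this picture survives in larger systems.

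Later numerical work has refined the return maps [4], and many individual periodic orbits have been validated by computer [5]. The strongest rigorous results are those of Wilczak and Zgliczyński [6,7]. They prove, with computer assistance, that there are binary symbolic dynamics and infinitely many periodic and connecting orbits at the single size $L=2\pi/\sqrt{0.1212}$. Their solutions can be repeated to fill multiples of that length.

Here we construct horseshoes analytically, in cells of arbitrarily large size. To our knowledge, neither an analytic proof of temporal chaos nor chaos of arbitrarily small amplitude was known for this equation.

Several ingredients are borrowed. The leading-order profile belongs to the small steady states studied by Michelson [8]. The exponentially small wave emitted by a *steady* weak front was analyzed in Refs. [9–11]; we need a time-dependent version and prove it below. Coding by branches of the logarithm is familiar from the exponential map [12], and steering neutral directions by the choice of symbols is the idea behind blenders [13]. Turaev and Zelik [14] proved chaos analytically for Ginzburg-Landau equations, by a different mechanism.

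The results are stated in Sec. I. Section II constructs the slow part of the solution, and Sec. III the fast part and the delay equation. The symbolic dynamics is built in Sec. IV. Section V summarizes what is and is not proved.

## I. Kuramoto-Sivashinsky equation

We study
$$u_t=(u^2)_x-u_{xx}-u_{xxxx},\qquad u(x+L,t)=u(x,t)=-u(-x,t),\tag{1}$$
and write $f^t$ for its semiflow on the odd periodic functions in $H^2$.

**Theorem.** *Fix integers $M\ge2$ and $n_0\ge1$. For every large integer $N$ there is an interval of system sizes $L=4\pi N-3\pi+o(1)$, of length at least $N^{-1/2}$, on which the following hold with a return time $t_L\sim\pi N^{3/2}/\sqrt2$.*

1. *There is a compact set $\Sigma=f^{t_L}\Sigma$ on which $f^{t_L}$ is semiconjugate onto the full shift on $M$ symbols.*
2. *For each $n\le n_0$ there are at least $M^n$ distinct periodic orbits of prime period $(2n+o(1))t_L$.*
3. *All these solutions satisfy $|u(x,t)|\le2N^{-1/2}$ for all $x$ and $t$.*

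**Corollary.** *For every sufficiently large $L$, Eq. (1) has an $M$-symbol horseshoe in the sense of item 1, of amplitude $O(L^{-1/5})$. The topological entropy of (1) is bounded away from zero as $L\to\infty$.*

*Proof.* If $L\ge200N^{5/2}$, then $L/j$ lies in the $N$th interval for some integer $j$, and solutions of period $L/j$ also have period $L$. Take $N=\lfloor(L/200)^{2/5}\rfloor$ for the first claim. For the second, keep $N$ fixed and use the entropy bound $(\log M)/t_{L/j}$. ∎

### A. Scaling and parameters

Put $\xi=\varepsilon(x-L/4)$, $s=-\varepsilon^2t$, $\ell=\varepsilon L/4$ and $u=-\varepsilon g'$. Primes and $\partial$ denote $\xi$-derivatives, and $D=-i\partial$. For any function $\gamma(s)$, Eq. (1) follows from
$$g_s=Pg+g'^2-\gamma(s),\qquad P=\partial^2+\varepsilon^2\partial^4.\tag{2}$$
We construct solutions bounded for all $s\in\mathbb R$, so reversing time is harmless. We require $g$ to be symmetric about the *walls* $\xi=\pm\ell$, hence $4\ell$-periodic. "Even" and "odd" will refer to $\xi\to-\xi$, and $y$ is the distance to the nearest wall.

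Let
$$a=\sqrt2\sum_{j\in\mathbb Z}\operatorname{sech}(\xi-(2j+1)\ell),\qquad k=\pi N/\ell,\qquad T=\ell/2.$$
Then $a\asymp e^{-y}$ and $a''-a+a^3=O(e^{-2\ell}a)$. Our solutions will have the profile
$$g'=a'/a-\sqrt2\,a\sin k\xi+o(1).\tag{3}$$
This is a front $\tanh\xi$ at the center, with an oscillating layer at each wall.

Let $R$ be a large constant and $m=\sqrt{2\pi}\,e^{-R}$. With $\hat P(\kappa)=\varepsilon^2\kappa^4-\kappa^2$, we determine $\varepsilon$ and $\ell$ from
$$\hat P(k)=3+\frac{m-19/6}{T},\qquad \frac{\pi d_*}{8}\,\varepsilon^{-3}e^{\ell-\pi/(2\varepsilon)}=m.\tag{4}$$
The absolute constant $d_*\in[1,2]$ is defined in Sec. III A.

The first equation gives $1/\varepsilon=k+O(1/k)$. The second becomes
$$\pi N/k-\pi k/2+3\log k+O(1/k)=\text{const}-R,$$
whose left side has derivative $-\pi+o(1)$ near $k=\sqrt{2N}$. Hence
$$k\sim\sqrt{2N},\qquad \varepsilon\ell\to\pi/2,\qquad L=4\pi N\bigl(1+\hat P(k)/k^2\bigr)^{-1/2}=4\pi N-3\pi+o(1),$$
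and $dL/dR=(6+4m+o(1))/k$. Letting $R$ range over a unit interval gives the interval of sizes in the Theorem. We set $t_L=T/\varepsilon^2$.

### B. Conventions

Until Sec. IV B, $R$ is fixed, constants may depend on it, and $N\to\infty$. We put $\delta=1/100$ and $K=\varepsilon^{-3/5}$. The supremum norm in $(\xi,s)$ is $\|\cdot\|$, the spatial mean is $\langle\cdot\rangle$, and
$$|h|_*=\int_{-2\ell}^{2\ell}\ \sup_{s,\ |\xi'-\xi|\le1}|h(\xi',s)|\,d\xi .$$
Thus $\|h\|\lesssim|h|_*\lesssim\ell\|h\|$. We write $O_*$ for bounds in this norm.

Two averages in time will appear:
$$\mathcal Gh(s)=\int_{\mathbb R}\frac{e^{-(t-T)^2/T}}{\sqrt{\pi T}}\,h(s-t)\,dt,\qquad Jh(s)=\frac1T\int_0^Th(s-t)\,dt.$$
The symbol $1-4(1-e^{-z})/z$ of $1-4J$ equals $-3$ at $z=0$. A zero $z=i\nu\neq0$ would require $i\nu=4(1-e^{-i\nu})$, hence $\cos\nu=1$ and $\nu=0$. So we can fix $\eta\in(0,1)$ with no zeros in $|\mathrm{Re}\,z|\le2\eta$. By Wiener's lemma $1-4J$ is invertible, and $J(1-4J)^{-1}$ has a kernel that is $O(T^{-1}e^{-2\eta|t|/T})$.

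**Differences.** When a quantity depends on the unknowns, each bound stated for it is also asserted for its Lipschitz constant. This includes the norms obtained by inserting a weight $e^{-\eta|s-s_0|/T}$, uniformly in $s_0$. The same computation proves both bounds. Our estimates use products, analytic functions, and convolutions in $s$ whose kernels obey the same bounds after multiplication by $e^{\eta|t|/T}$. A difference of products is estimated one factor at a time.

## II. Method of Cole-Hopf envelopes

Let $\gamma=1+\Gamma(s)/T$ with $\|\Gamma\|\lesssim1$. Let $r$ have spatial spectrum in $[-K,K]$, with $|r|_*\lesssim\varepsilon^{-\delta}$. Both are determined in Sec. III. The slow part of $g$ will be $\log\Phi$, where
$$\Phi_s=\Phi''-\gamma\Phi+F,\qquad F=\Phi^3+\varepsilon\Phi^2r.\tag{5}$$
Define the entire function $\varphi$, and $q,p,\rho$, by
$$(\varphi,\ q\varphi)(s)=e^{-\int_{s-2}^s\gamma}\,e^{2\partial^2}(\Phi,\ F)(s-2),\qquad p=\varphi'/\varphi,\qquad\rho=\log(\Phi/\varphi).$$
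Then $\varphi_s=\varphi''-\gamma\varphi+q\varphi$.

**Lemma 1.** *Equation (5) has a solution with $\Phi\asymp\varphi\asymp a$ and $\Phi/a-1=O(\varepsilon^{1-\delta}(1+y))$, with the following properties.*

*(a) There is an even function $G_\gamma$, depending only on $\Gamma$, such that for $1\le j\le4$*
$$\|\partial^j(G_\gamma-\log a)\|\lesssim\varepsilon,\qquad T\langle G_\gamma'^2-(a'/a)^2\rangle=J\Gamma+o(1),$$
$$|\partial^j(\log\Phi-G_\gamma)|_*\lesssim\varepsilon^{1-\delta}(\varepsilon^{-1/2}+K^{j-1}),\qquad|a^{-1}\partial^j\rho|_*\lesssim1+\varepsilon^{1-\delta}K^{j-1}.$$
*Also $|q/a|_*+|p'''|_*\lesssim1$.*

*(b) For $|\xi|\le\ell/4$,*
$$\Phi=4\sqrt2\,e^{-\ell-I}\Bigl[\cosh\bigl((1+\mu)\xi+\varepsilon Y\bigr)+O\bigl(\varepsilon^{3/2-\delta}(1+\xi^2)\cosh\xi\bigr)\Bigr],$$
*where $I=J\Gamma+O(\varepsilon^{1/2})$, $\mu=\mathcal G\Gamma/(2T)$ and $Y=\mathcal GY_0[r]$. The linear operator $Y_0$ is a convolution in $s$ with exponentially decaying memory, and $\|Y_0[r]\|\lesssim|r|_*$. It vanishes on even $r$, and $Y_0[-2a\operatorname{sgn}\xi]=1+o(1)$.*

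*(c) In $|\mathrm{Im}\,\xi|\le2$ the zeros of $\varphi$ are simple. They lie at $2j\ell-i\pi/2+i\varepsilon Z_j$ and the conjugate points, where $Z_j=Z$ for even $j$ and $Z_j=\bar Z$ for odd $j$. Moreover*
$$Z=\mathcal G\Gamma+iY+o(1),\qquad\varepsilon Z_s=O(1).$$
*Away from these zeros, $p=O(1)$ and $q=O(a(\mathrm{Re}\,\xi))$.*

*Proof.* Let $E(s,t)=\exp(-T^{-1}\int_{s-t}^s\Gamma)$. The bounded solution of the first equation in (5) is
$$\mathcal HF=\frac12\int_{\mathbb R}\int_0^\infty e^{-d}\varpi_d(t)E(s,t)F(\xi',s-t)\,dt\,d\xi',\qquad \varpi_d(t)=\frac{e^{-(d-2t)^2/4t}}{\sqrt{\pi t}},$$
where $d=|\xi-\xi'|$.

The probability density $\varpi_d$ has generating function $\int\varpi_de^{\lambda t}dt=(1-\lambda)^{-1/2}e^{d-d\sqrt{1-\lambda}}$, and is concentrated at $t=d/2+O(\sqrt{1+d})$. In $L^1(dt)$, its first $d$-derivative is $O((1+d)^{-1/2})$ and its second is $O(1/d)$ for $d\ge1$. In the same norm, $\varpi_\ell$ differs from the kernel of $\mathcal G$ by $O(\varepsilon^{1/2})$. A weight $e^{C\varepsilon t}$ costs a factor $O(e^{C'\varepsilon d})$ in these bounds. Since $e^{-d}a(\xi')\lesssim a(\xi)$,
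$$\|a^{-1}\mathcal H(ah)\|\lesssim|h|_*.\tag{6}$$

*Dependence on $\Gamma$.* Set $\Phi_\gamma=\mathcal Ha^3$, $G_\gamma=\log\Phi_\gamma$ and $\bar E(d)=\int\varpi_dE\,dt$. We have $|\partial_t\log E|\lesssim\varepsilon$, and the $d$-derivatives of $\varpi_d$ have zero integral. So for $d\lesssim\ell$,
$$\bar E=E(s,d/2)\bigl(1+O(\varepsilon\sqrt{1+d})\bigr),\qquad\bar E'=O(\varepsilon),\qquad\bar E''=O(\varepsilon d^{-1/2})\quad(d\ge1).$$
Placing the derivatives on $a^3$ and replacing $\bar E(d)$ by $\bar E(y)$ gives $\partial^j\Phi_\gamma=\bar E(y)(\partial^ja+O(\varepsilon a))$. This proves the first bound in (a).

The function $a'/a-\operatorname{sgn}\xi$ has bounded $L^1$ norm on $[-\ell,\ell]$. Therefore
$$T\langle G_\gamma'^2-(a'/a)^2\rangle=\bigl[G_\gamma-\log a\bigr]_0^\ell+O(\varepsilon)=J\Gamma+O(\varepsilon^{1/2}).$$

*Existence.* Write $F=a^3+a^2f$, so that $\Phi=\Phi_\gamma+\Phi_f$ with $\Phi_f=\mathcal H(a^2f)$. Let $\mathcal H_0$ denote $\mathcal H$ at $\Gamma=0$. For $|f|_*\lesssim\varepsilon^{1-\delta}$, Eq. (5) reads
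$$f-3\mathcal H_0(a^2f)=h,\qquad h=3(\Phi_\gamma-a)+\varepsilon(\Phi_\gamma/a)^2r+O_*(\varepsilon^{2-2\delta}).\tag{7}$$

On even functions on the line, $\partial^2-1+6\operatorname{sech}^2$ has spectrum $\{3\}\cup(-\infty,-1]$. By a partition of unity, the Neumann operator $\partial^2-1+3a^2$ on $[-\ell,\ell]$ has no spectrum in $[-1/2,1/2]$ for large $\ell$. Hence
$$f=h+3(\partial_s-\partial^2+1-3a^2)^{-1}(a^2h)$$
inverts the left side of (7) on $L^\infty_sL^2_\xi$, with exponentially decaying memory. The map $f\mapsto\mathcal H_0(a^2f)$ is bounded from that space to $|\cdot|_*$, so $|f|_*\lesssim|h|_*$. Contraction now gives a solution with $|f|_*\lesssim\varepsilon^{1-\delta}$.

*Derivatives.* On $[-\ell,0]$ apply $\partial+1$ to $\Phi_f$. Sources at $\xi'<\xi$ enter through $e^{-d}\partial_d\varpi_d$. The others contribute $O(a(e^{-y}+e^{-|\xi|})\|f\|)$. The right half is symmetric, so
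$$|(\Phi_f/a)'|\lesssim\bigl((1+y)^{-1/2}+e^{-|\xi|}\bigr)\|f\|,\qquad|(\Phi_f/a)'|_*\lesssim\varepsilon^{1/2-\delta}.$$

Split $\mathcal H$ at $t=2$; the part $t>2$ of $\mathcal HF$ is $\varphi$. Put $\varphi_0=e^{2\partial^2}a$. For any $h$, the quotient $e^{2\partial^2}h/\varphi_0$ is an average of $h/a$ against a smooth probability kernel with Gaussian decay. Each of its derivatives is therefore $O_*(|(h/a)'|_*)$.

The part $t<2$ preserves the weight $a^2$ and gains one derivative. Since $|\partial^jr|_*\lesssim K^j|r|_*$, induction in (5) gives $|\partial^jf|_*\lesssim\varepsilon^{1-\delta}K^j$. The bounds for the two parts give the rest of (a).

*The center.* From $\partial_t\varpi_d=\partial_d^2\varpi_d-2\partial_d\varpi_d$ we get
$$\bar E''-2\bar E'=T^{-1}\int\varpi_dE\,\Gamma(s-t)\,dt.$$
Hence, for $|d-\ell|\le\ell/2$,
$$\bar E(d)=\bar E(\ell)\,e^{-\mu(d-\ell)}+O\bigl(\varepsilon^{3/2}(1+|d-\ell|)^2\bigr).$$
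Likewise $\int\varpi_dE\,f(\xi',s-t)\,dt=\bar E(\ell)\mathcal Gf+O(\varepsilon^{3/2-\delta}(1+|d-\ell|))$. Sources farther than $\ell/4$ from the walls are exponentially negligible.

Up to a common factor and the stated error, the walls $\pm\ell$ thus contribute $(1+\mathcal G\delta_\pm)e^{\pm(1+\mu)\xi}$ to $\Phi$. Here
$$\delta_\pm[f]=\int e^{\mp\xi}a^2f\,d\xi\Big/\int e^{\mp\xi}a^3\,d\xi,$$
with both integrals over $|\xi\mp\ell|<\ell$.

Define $Y_0[r]$ as $(\delta_+-\delta_-)/2$ evaluated on $(1-3\mathcal H_0a^2)^{-1}r$. In (7) we have $|\delta_\pm[f]|\lesssim\|a^{1/2}h\|$, so dropping the factor $(\Phi_\gamma/a)^2$ costs $O(\varepsilon^{2-\delta})$. Even terms do not affect $\delta_+-\delta_-$. Finally $(1-3\mathcal H_0a^2)(a\operatorname{sgn}\xi)=-2a\operatorname{sgn}\xi$ up to an exponentially small error. This proves (b).

*Zeros.* The probability density proportional to $\operatorname{sech}\xi'\,e^{-(\xi-\xi')^2/8}$ has variance at most 4, because it is log-concave relative to a Gaussian of variance 4 [15]. Its characteristic function therefore has modulus at least $1/2$ at frequencies up to $1/2$. It follows that $e^{2\partial^2}\operatorname{sech}$ has modulus $\asymp e^{-|\mathrm{Re}\,\xi|}$ in the strip.

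So $|\varphi_0|\asymp a$ within distance $\ell/2$ of a wall. For $|\mathrm{Re}\,\xi|\le\ell/2$, $\varphi_0$ is a multiple of $\cosh\xi+O(e^{|\mathrm{Re}\,\xi|-\ell})$. Locally $\varphi$ is a multiple of $\varphi_0+O(\varepsilon^{1-\delta}a)$, and Rouché's theorem counts its zeros. Applying $e^{2\partial^2}$ to (b) locates them, since $4\varepsilon T\to\pi$. Their velocity is $-\varphi_s/\varphi'=O(1)$. ∎

## III. The front and the carrier wave

### A. Emission from the front

The zero of $\varphi$ is a pole of the front. It determines how strongly the front excites the wavenumber $1/\varepsilon$.

Let $V(z)=\sum_{n\ge0}(2n+1)d_nz^{2n}$, with $d_0=1$, solve
$$z(1-z^2)V(z)=\int_0^zV(t)V(z-t)\,dt.\tag{8}$$
Comparing coefficients gives $d_1=1$ and
$$d_n-d_{n-1}=\sum_{0<i<n}\frac{(2i+1)!\,(2n-2i+1)!}{(2n-1)\,(2n+1)!}\,d_id_{n-i}\le\frac{3d_{n-1}^2}{4n^2-1}.$$
So $d_n$ increases, and $1/d_n\ge1-\sum_{j\ge2}3/(4j^2-1)=1/2$. Thus $d_n\uparrow d_*\in[1,2]$. On $[0,1)$ this gives
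$$V-1\lesssim\frac{z^2}{(1-z)^2},\qquad V^{(j)}\lesssim(1-z)^{-2-j},\qquad V\sim\frac{d_*}{2(1-z)^2}\quad(z\to1).\tag{9}$$

Put $\Lambda=\sqrt{\log(1/\varepsilon)}$ and $\kappa_c=1/\varepsilon-\Lambda$. Let $\chi=\chi(D)$ be a smooth even cutoff, equal to 1 for $|\kappa|\le\kappa_c$ and to 0 for $|\kappa|\ge\kappa_c+1$.

**Lemma 2.** *Suppose also that $\|Y\|\lesssim1$. There is a real solution of*
$$\vartheta_s=P\vartheta+\chi B,\qquad B=\varepsilon^2p'''+2p\vartheta'+\vartheta'^2-q\vartheta,\tag{10}$$
*with $\vartheta_s$ and every $\partial^j\vartheta$ of size $O(\varepsilon^2)$. Let $\Psi=\Phi e^\vartheta$. Define $\sigma$ by requiring $\varepsilon\Psi\sigma e^{ik\xi}$ to be the positive-frequency part of $(1-\chi)B$. Then $|\sigma|+|\sigma'|\le\varepsilon^{-o(1)}e^{-|\xi|}$ on $[-\ell,\ell]$, and*
$$S_{\rm out}:=-\frac1{2\sqrt2}\int_{-\ell}^\ell\sigma\,d\xi=m\,e^{Z+I}+o(1).\tag{11}$$

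*Proof.* Choose a smooth $\theta\ge0$, supported in $[-1,1]$, with $\int\theta=1$. Define the *blocks* of a function $h$ by
$$h_\kappa=\theta(D-\kappa)\,h^\sharp,\qquad h^\sharp=e^{\pi D/2}h.$$
Here $h^\sharp=\int h_\kappa\,d\kappa$ is understood block by block. We have
$$\|(h\tilde h)_\kappa\|\lesssim\iint_{|\nu+\nu'-\kappa|\le3}\|h_\nu\|\,\|\tilde h_{\nu'}\|\,d\nu\,d\nu',$$
and $\|h_{-\kappa}\|\lesssim e^{-\pi\kappa}\|h_\kappa\|$ for real $h$, if $\theta$ is taken even.

For an amplitude $v(\nu)$ supported in $\nu\ge0$, set
$$[v]=-i\sum_j\int v(\nu)\,e^{\varepsilon\nu Z_j+i\nu(\xi-2j\ell)}\,d\nu.$$
For the smooth amplitudes used below, $[v][\tilde v]=-i[v*\tilde v]$. The omitted cross terms $j\ne j'$ are smaller than any power of $\varepsilon$.

Let $\Theta$ be a smooth step from 0 to 1 on $[0,1]$. Shifting contours with Lemma 1(c) shows that $p^\sharp-[\Theta]$ has blocks $O(e^{-c|\kappa|})$. The blocks of $q$ are $O(e^{-c|\kappa|}+e^{-\ell+C\varepsilon|\kappa|})$.

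*Approximate solution.* Let $v(\nu)=\Theta\chi\,(V(\varepsilon\nu)-1)$. Let $\vartheta_0$ be the real mean-zero function for which $(\vartheta_0')^\sharp$ has positive-frequency part $[v]$. On the real axis, $\partial_s\vartheta_0$ and every $\partial^j\vartheta_0$ are $O_*(\varepsilon^2)$. The principal parts of $(-P\vartheta_0)^\sharp$ and $B(\vartheta_0)^\sharp$ are, respectively,
$$-i[\nu(1-\varepsilon^2\nu^2)v],\qquad-i[\varepsilon^2\nu^3\Theta+2\Theta*v+v*v].\tag{12}$$
Without the cutoffs $\Theta$ and $\chi$ these agree, by (8).

The residual $h_0=\chi B(\vartheta_0)-(\partial_s-P)\vartheta_0$ therefore comes from the two cutoffs, from $p^\sharp-[\Theta]$, from $q$, and from $\varepsilon Z_s=O(1)$. By (9), each contribution obeys
$$\|(h_0)_\kappa\|\lesssim\varepsilon^2(1+\kappa)^2(1-\varepsilon\kappa)^{-2},\qquad0\le\kappa\le\kappa_c+2.$$
Also $|h_0|_*\lesssim\varepsilon^2$, by Lemma 1(a).

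With a large constant $\lambda_0$, define
$$\Omega(z)=z^{3/2}(1-z)^{-5/2}e^{\lambda_0z},\qquad\omega(\kappa)=\varepsilon^{1/2}\Omega(\varepsilon\max(\kappa,1)),$$
$$\mathcal N(h)=\varepsilon^{-2}|h|_*+\sup_{0\le\kappa\le\kappa_c+2}\frac{\|h_\kappa\|}{(1+\kappa)(1-\varepsilon\kappa)\,\omega(\kappa)}.$$
Since $(1+\kappa)(1-\varepsilon\kappa)\gtrsim1$, we have $\mathcal N(h_0)\lesssim1$.

*Linear estimate.* On functions with spectrum in $|\kappa|\le\kappa_c+1$, consider the finite system of ordinary differential equations
$$(\partial_s-P)\vartheta_1=\chi\bigl(2(p+\vartheta_0')\vartheta_1'-q\vartheta_1\bigr)+h.$$
We claim that it has a bounded solution with
$$\|\vartheta_1\|\lesssim\varepsilon^2\mathcal N(h),\qquad\|(\vartheta_1')_\kappa\|\lesssim\omega(\kappa)\mathcal N(h).\tag{13}$$
It suffices to prove this uniformly for zero data on finite time intervals, and then send the initial time to $-\infty$.

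Fix a large constant $K_1$. Let $X$ and $X_1$ be the suprema of $\|(\vartheta_1')_\kappa\|/\omega(\kappa)$ over $[K_1,\kappa_c-2]$ and $[\kappa_c-2,\kappa_c+2]$. The quantity $X_0=\varepsilon^{-2}\|\vartheta_1\|$ controls the blocks below $K_1$.

Multiplication by $\varphi$ conjugates $\partial_s-\partial^2-2p\partial+q$ to $\mathcal H^{-1}$. Treat the fourth derivative, the $\vartheta_0'$ term and the exponentially small cutoff error as forcing. Then (6) gives
$$X_0\lesssim\mathcal N(h)+o(1)(X_0+X+X_1).\tag{14}$$

On one block, a multiplier differs from its central value by an operator bounded by its first two derivatives. So for $K_1\le\kappa\le\kappa_c-2$ the operator $\partial(\partial_s-P)^{-1}$ has norm at most
$$\frac{\kappa+C}{\kappa^2(1-\varepsilon^2\kappa^2)-C\kappa}=\frac{1+O(K_1^{-1}+\Lambda^{-1})}{\kappa(1-\varepsilon^2\kappa^2)}.\tag{15}$$

Let $\tilde h$ be a block at $\nu<\kappa-5$. At frequencies near $\kappa$, multiplying $[\Theta]$ by $\tilde h$ just multiplies its $j$th term by
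$$\tilde h(2j\ell+i\varepsilon Z_j)=e^{-\varepsilon\nu Z_j}\bigl(\tilde h(2j\ell)+O(\varepsilon\|\tilde h\|)\bigr).$$
The Fourier transform of $\theta$ is bounded by 1 and decays rapidly. Hence
$$\|\theta(D-\kappa)([\Theta]\tilde h)\|\le(1+o(1))\,e^{C\varepsilon(\kappa-\nu)}\|\tilde h\|.$$

The blocks below $\kappa$ thus enter $2(p+\vartheta_0')\vartheta_1'$ through a kernel bounded by $2+o(1)+Ct(1-t)^{-2}$, where $t=\varepsilon(\kappa-\nu)$. Two elementary inequalities control this kernel:
$$2\int_0^z\Omega\le\tfrac45z(1-z^2)\Omega(z),\qquad\int_0^z\frac{t\,\Omega(z-t)}{(1-t)^2}\,dt\le\frac C{\lambda_0}\,z(1-z^2)\Omega(z).$$
The first follows from $(z(1-z^2)\Omega)'\ge(\frac52+\frac52z-2z^2)\Omega\ge\frac52\Omega$. For the second, use $t/(1-z+t)\le z$ on $t\le1/2$, and $e^{-\lambda_0t}\le e^{-\lambda_0/2}$ on $t\ge1/2$.

All other terms are bounded by a constant times $\omega(\kappa)$ times the norm of $\vartheta_1$, and (15) makes them small. Choosing $\lambda_0$ and then $K_1$ large gives
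$$X\le0.9X+o(1)X_1+C(X_0+\mathcal N(h)).$$
The edge blocks obey the same estimates with larger constants, and they span an interval of length $O(1)$. So $X_1\le C(X+X_0+\mathcal N(h))+o(1)X_1$. Together with (14), this proves (13).

Since $\Omega*\Omega\lesssim z(1-z)\Omega$, we have $\mathcal N(\chi\vartheta_1'^2)\lesssim\varepsilon^{1/2}$ when $X_0,X,X_1$ are bounded. Contraction gives a solution $\vartheta=\vartheta_0+\vartheta_1$ of (10). Summing its blocks with the factors $e^{-\pi\kappa/2}$ gives the $O(\varepsilon^2)$ bounds.

*The emitted wave.* Let $\kappa_c\le\nu\le1/\varepsilon+2$. Up to a relative error $o(1)$, the mass of $v$ lies within $\varepsilon^{-1/2}$ of $\kappa_c$. By (9), the second amplitude in (12) is therefore
$$(2+o(1))\int v=(1+o(1))\frac{d_*}{\Lambda\varepsilon^2}.$$
The other terms of $B$ have blocks $O(\varepsilon^{-2}\Lambda^{-3/2})$ there, by (13). Up to $\kappa=3/(2\varepsilon)$, all blocks of $(1-\chi)B$ are $O(\varepsilon^{-2}/\Lambda)$. Beyond that they are bounded by a power of $\kappa$ times $e^{C\varepsilon\kappa}$.

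Summing the blocks and using (4) gives $|\sigma|+|\sigma'|\lesssim e^{C\Lambda}e^{-|\xi|}$. By Lemma 1(b), we may then replace $1/\Psi$ in (11) by $e^{\ell+I}\operatorname{sech}\xi/(4\sqrt2)$.

The Fourier transform of $\operatorname{sech}$ is $\pi\operatorname{sech}(\pi\nu/2)$. So block $\kappa$ contributes $O(e^{-\pi\kappa/2-\pi|k-\kappa|/2}\|B_\kappa\|)$ to $\int\operatorname{sech}\xi\,e^{-ik\xi}(1-\chi)B\,d\xi$. Only the principal part on $[\kappa_c,1/\varepsilon]$ matters, and the integral equals
$$-\frac{d_*(e^Z+o(1))}{\Lambda\varepsilon^2}\int_{\kappa_c}^{1/\varepsilon}\frac{\pi e^{-\pi\nu/2}\,d\nu}{\cosh(\pi(k-\nu)/2)}=-\frac{2\pi d_*}{\varepsilon^2}\,e^{-\pi/(2\varepsilon)}\bigl(e^Z+o(1)\bigr).$$
With (4), this is (11). ∎

The order $\varepsilon^{-2}e^{-\pi/(2\varepsilon)}$ agrees with the steady result of Ref. [10].

### B. Carrier wave

Let $\Pi$ be a smooth even Fourier cutoff, equal to 1 on $[-K/2,K/2]$ and supported in $[-K,K]$. Let $\Pi_\perp$ be $1-\Pi$ with the mode $\cos k\xi$ removed. Put
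$$\mathcal M=\partial_s-P+\hat P(k),\qquad Q=1+\varepsilon^2\partial^2.$$
Using a smooth cutoff equal to 1 on $|\kappa-k|\le K/8$ and supported in $|\kappa-k|\le K/4$, decompose a real function as
$$w=\sqrt2\,\mathrm{Re}(\alpha e^{ik\xi})+\tilde w.$$
Define
$$\|w\|_\circ=\varepsilon^{-1}\|w\|+\|w'\|+\varepsilon^{-1/2}\bigl(|Qw|_*+|Qw'|_*+|\tilde w'|_*\bigr).$$

**Lemma 3.** *The bounded solution of $\mathcal Mw=\Pi_\perp h$ with no $\cos k\xi$ component and no spectrum in $|\kappa|<K/2$ satisfies $\|w\|_\circ\lesssim\log(1/\varepsilon)|h|_*$. If $h$ has spectrum in $|\kappa|\ge3k/2$, then $\|w\|_\circ\lesssim\varepsilon^{1/2}|h|_*$ and $\alpha=0$.*

*If $h=2\,\mathrm{Re}(\sigma e^{ik\xi})$, where $\sigma(2\ell-\xi)=\overline{\sigma(\xi)}$ and $\sigma$ obeys the bounds of Lemma 2, then*
$$\mathcal GY_0[2\varepsilon^{-1}a\,\mathrm{Re}\,\alpha]=-\frac1{2\sqrt2}\,\mathcal G\,\mathrm{Im}\int_{-\ell}^\ell\sigma\,d\xi+o(1).\tag{16}$$

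*Proof.* For $\kappa\ge K/2$,
$$|\hat P(\kappa)-\hat P(k)|\asymp\varepsilon^2\kappa^2(\kappa+k)|\kappa-k|.$$
Use smooth dyadic pieces of three kinds:

- $\kappa\asymp\lambda$ with $K\lesssim\lambda\lesssim k/2$, where this rate is $\asymp\lambda^2$;
- $|\kappa-k|\asymp\lambda$ with $1/\ell\lesssim\lambda\lesssim k$, where it is $\asymp\lambda/\varepsilon$;
- $\kappa\asymp\lambda\ge2k$, where it is $\asymp\varepsilon^2\lambda^4$.

On each piece, integrate in the direction of $s$ in which the solution decays. After rescaling $\kappa$ by $\lambda$, the kernel is seen to have space-time $L^1$ norm $O(1/\text{rate})$. As a map from $|\cdot|_*$ to $\|\cdot\|$ it gains a further factor $\min(1,\lambda)$. On pieces of the second kind the symbol of $Q$ is $O(\varepsilon\lambda)$. Summing gives the first two claims.

For (16), commute $\mathcal G$ onto $h$ and note that $\partial_s\mathcal G$ has norm $O(\varepsilon^{1/2})$. Let $w_0$ solve the static equation $(\hat P(k)-P)w_0=\Pi_\perp\mathcal Gh$. Then $|\partial_sw_0|_*\le\varepsilon^{1/2-o(1)}$, so $\|\mathcal Gw-w_0\|\le\varepsilon^{3/2-o(1)}$.

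We have $\hat P(k)-\hat P(k+\nu)=-(2\nu/\varepsilon)(1+O(\varepsilon(1+|\nu|)))$. The Fourier coefficients of $\sigma$ are at most $\varepsilon^{1-o(1)}/(1+|\nu|)$. Up to $o(\varepsilon)$, the envelope of $w_0$ is therefore the mean-zero solution of
$$\alpha'=-\frac{i\varepsilon}{\sqrt2}\,\mathcal G(\sigma-\langle\sigma\rangle).$$
The mean $\langle\sigma\rangle$ is real. Near the walls, the odd part of $\mathrm{Re}\,\alpha$ is thus $\frac{\varepsilon}{2\sqrt2}\operatorname{sgn}\xi\;\mathcal G\,\mathrm{Im}\int\sigma$. It varies slowly in $s$, so Lemma 1(b) gives (16). ∎

### C. Delay equation

We now look for $g=G+\varepsilon\Psi W$, where $G=\log\Psi$. By (5) and (10),
$$-G_s+PG+G'^2-\gamma=-F/\Phi+\varepsilon^2\rho''''+2\rho'\vartheta'+q\vartheta+(1-\chi)B.$$
So (2) is exactly
$$\begin{aligned}W_s={}&PW+4G'QW'+6\frac{\Psi''}\Psi QW-(G_s+3G'^2+5G'')W+\varepsilon^2\,\frac{4\Psi'''W'+\Psi''''W}\Psi\\&+\varepsilon\Psi(W'+G'W)^2-e^{-\vartheta}\Bigl(\frac\Phi\varepsilon+r\Bigr)+\frac{\varepsilon^2\rho''''+2\rho'\vartheta'+q\vartheta}{\varepsilon\Psi}+2\,\mathrm{Re}(\sigma e^{ik\xi}).\end{aligned}\tag{17}$$

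We first solve this with a prescribed emission $S(s)$. Fix an even bump $\beta_0$ of integral 1, and replace $\sigma$ in (17) by $\sigma-2\sqrt2(S-S_{\rm out})\beta_0$, reflected at the walls. The modified equation coincides with (17) when $S=S_{\rm out}$.

**Proposition.** *For continuous complex $S$ with $\|S\|\lesssim1$, the modified equation has a solution of the form (3), and*
$$S_{\rm out}=m\exp\bigl(\mathcal G(S-m)+\mathcal K\,\mathrm{Re}(S-m)+o(1)\bigr),\qquad\mathcal K=(1+4\mathcal G)J(1-4J)^{-1}.\tag{18}$$
*The map $S\mapsto S_{\rm out}$ commutes with time translations and with complex conjugation.*

*Proof.* Write
$$W=W_0+\frac{\varepsilon a}{12}\cos2k\xi+w,\qquad W_0=\sqrt2\cos k\xi,\qquad r=\Pi(2\varepsilon^{-1}a\,\mathrm{Re}\,\alpha)+\tilde r.$$
The unknowns are $(\Gamma,w,\tilde r)$. They range over a large fixed ball in the norm
$$\|\Gamma\|+\varepsilon^\delta\|w\|_\circ+|\tilde r|_*+\|\mathcal GY_0[2\varepsilon^{-1}a\,\mathrm{Re}\,\alpha]\|,$$
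on which Lemmas 1 and 2 apply.

Call a term *small* if it is $O_*(\varepsilon^{1/10})$. Call it a *harmonic* if it is $O_*(\varepsilon^{-\delta})$ and, up to a small term, has spectrum in $|\kappa|\ge3k/2$. The terms of (17) are as follows.

- By (5) and Lemma 1(a), $G_s+3G'^2+5G''$ equals $4G_\gamma'^2+6G_\gamma''+a^2-\gamma$ plus a small term. It differs from $\hat P(k)$ by $O_*(1)$, and this difference times $w$ is small.
- The term containing $\rho$ and $q$ is $O_*(\varepsilon+\varepsilon^{2-\delta}K^3)=O_*(\varepsilon^{1/5-\delta})$. The terms containing $Qw$, $Qw'$ or $\Psi''''$ are also small.
- Up to small terms, $4G'QW_0'+4\varepsilon^2\Psi'''W'/\Psi=\varepsilon\beta\sin k\xi$. Here $\beta(\xi)$ is fixed, odd and bounded, with $|\beta'|_*\lesssim1$.
- We have $\varepsilon\Psi W_0'^2=\varepsilon^{-1}\Psi(1-\cos2k\xi)$ plus a small term. The first part cancels $e^{-\vartheta}\Phi/\varepsilon$ up to a small term. The second cancels the linear terms in $\frac{\varepsilon a}{12}\cos2k\xi$ up to a harmonic.
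- The cross term of $W_0'$ with the second harmonic is $a^2W_0/6$ plus a harmonic. Its cross term with $G'W$ is a harmonic.
- The cross term $2\varepsilon\Psi W_0'w'$ is $2\varepsilon^{-1}a\,\mathrm{Re}\,\alpha$ plus a harmonic, because $\|\alpha'\|\lesssim K\varepsilon^{1-\delta}$ and $\tilde w'$ is small. The remaining quadratic terms are small.

The equation therefore takes the form $\mathcal Mw+\tilde r=h$, where
$$h=\mathcal VW_0+\varepsilon\beta\sin k\xi+2\,\mathrm{Re}(\sigma e^{ik\xi})+\text{harmonic}+\text{small},$$
$$\mathcal V=\hat P(k)+\gamma-4G_\gamma'^2-6G_\gamma''-\tfrac56a^2,\qquad\int_{-\ell}^\ell\sigma\,d\xi=-2\sqrt2\,S.$$
The function $\mathcal V$ is even, with $|\mathcal V|_*+|\mathcal V'|_*\lesssim1$. Up to exponentially small errors, $\langle a^2\rangle=1/T$ and $\langle(a'/a)^2\rangle=1-1/T$. So (4) and Lemma 1(a) give
$$T\langle\mathcal V\rangle=m+(1-4J)\Gamma+o(1).$$

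The $\cos k\xi$ component of the equation reads $T\langle\mathcal V\rangle=\mathrm{Re}\,S+o(1)$. It thus suffices to solve
$$\Gamma=(1-4J)^{-1}\mathrm{Re}(S-m)+o(1),\qquad w=\mathcal M^{-1}\Pi_\perp h,\qquad\tilde r=\Pi h.$$

Regard the right sides as a map of the ball. Lemma 3 gives $\varepsilon^\delta\|\mathcal M^{-1}\Pi_\perp h\|_\circ=o(1)$. One integration by parts in the oscillatory terms gives $|\Pi h|_*=o(1)$. The first two terms of $h$ are even, so they produce an even $\mathrm{Re}\,\alpha$, which $Y_0$ annihilates. By (16), the function in the last part of the norm is mapped to $\mathcal G\,\mathrm{Im}\,S+o(1)$.

All dependence on the unknowns lies in the $o(1)$ terms, so the map is a contraction. At its fixed point,
$$Z+I=\mathcal G\Gamma+J\Gamma+i\,\mathcal G\,\mathrm{Im}\,S+o(1).$$
Insert $\Gamma=\mathrm{Re}(S-m)+4J\Gamma+o(1)$ and use (11) to obtain (18). The symmetries follow from uniqueness, because $\xi\to-\xi$ conjugates $S$. ∎

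With $S=me^U$, the condition $S=S_{\rm out}$ follows from the delay equation
$$U=m\,\mathcal G(e^U-1)+m\,\mathcal K\,\mathrm{Re}(e^U-1)+\mathcal E[U],\qquad\mathcal E=o(1).\tag{19}$$
Each solution with $\|U\|\lesssim1$ gives a bounded solution of (1) for all $t\in\mathbb R$. It is smooth by parabolic regularity. Item 3 of the Theorem follows from (3), since $|\tanh|+\sqrt2\operatorname{sech}\le\sqrt3$.

## IV. Recurrent patterns

### A. Pulse trains

Use the time $\tau=s/\sqrt{T/2}$, and put $T_*=\sqrt{2T}$ and $b(\tau)=e^{-\tau^2/2}$. Then $m\mathcal G$ is convolution with $e^{-R}b$, followed by a delay $T_*$. We seek
$$U=R\sum_nX_n(\tau-nT_*)+U_0(\tau).$$
The pulses $X_n$ are analytic in $|\mathrm{Im}\,\tau|<2$ and uniformly bounded in the norm $\sup e^{|\mathrm{Re}\,\tau|}|X|$.

Up to $O(e^{-T_*/2})$,
$$e^U-1=(e^{U_0}-1)+\sum_ne^{U_0}\bigl(e^{RX_n(\tau-nT_*)}-1\bigr).$$
Assign the image of the $n$th summand under $m\mathcal G$ to pulse $n+1$, and assign all other terms of (19) to $U_0$. The operator $\mathcal K$ has norm bounded by an absolute constant, and it maps the sum to $O(1/T_*)$. Since $m$ is small, contraction gives $U_0=o(1)$ as a function of the sequence $(X_n)$. What remains of (19) is
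$$X_{n+1}=R^{-1}e^{-R}\,b*(e^{RX_n}-1)+\mathcal E_n.\tag{20}$$

The errors $\mathcal E_n$ depend on the whole sequence. As $N\to\infty$ they tend to zero, as do their Lipschitz constants in the norms with weights $e^{-\eta|n-n_1|}$. This remains true if differences of pulses are measured only in $L^1\cap L^\infty(\mathbb R)$.

### B. Return map

From now on we choose a large distance $\Delta$, then $R$, then $N$. Write
$$X=A_1b(\tau-z_1)+A_2b(\tau-z_2)+H.$$
Here $H$ is small, $z$ is near $z^*=(0,\Delta)$, and $A$ is near one of finitely many fixed vectors $A^*\in\mathbb C^2$ with $\mathrm{Re}\,A_j^*=1$. Then $X$ has a nondegenerate critical point $\zeta_j(X)$ near each $z_j$.

In the convolution in (20), deform $[z_j^*-1,z_j^*+1]$ into the broken line through $\zeta_j$. On that line $\mathrm{Re}(X-X(\zeta_j))\le-c|\tau-\zeta_j|^2$. On the rest of the real axis $\mathrm{Re}\,X\le3/4$. Laplace's method gives
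$$R^{-1}e^{-R}\,b*(e^{RX}-1)=\sum_{j=1}^2B_j(X)\bigl[b(\tau-\zeta_j)+H_j(X)\bigr]+H_3(X),$$
$$B_j(X)=R^{-3/2}\sqrt{\frac{2\pi}{-X''(\zeta_j)}}\;e^{R(X(\zeta_j)-1)}.$$
The remainders $H_1,H_2,H_3$ are $O(1/R)$. They are holomorphic in $X$ on a neighborhood independent of $R$, so their Lipschitz constants are also $O(1/R)$.

Consequently (20) holds if, for some integers $l_j^n$,
$$X_n(\zeta_j)=1+\frac{2\pi i\,l_j^n}R+\frac1R\log\Bigl(R^{3/2}A_j^{n+1}\sqrt{-X_n''(\zeta_j)/2\pi}\Bigr),\tag{21}$$
$$z^{n+1}=\zeta(X_n),\qquad H^{n+1}=\sum_jA_j^{n+1}H_j(X_n)+H_3(X_n)+\mathcal E_n.\tag{22}$$
In particular, the complex heights $h_n=RX_n(\zeta_j)$ obey
$$h_{n+1}\approx m\,h_n^{-1/2}e^{h_n},$$
with a relative error that is as small as we wish for large $\Delta$, $R$ and $N$. The integers $l_j^n$ label the inverse branches of this map.

### C. Symbolic dynamics

The heights are strongly expanding, but the positions $z^n$ are neutral. We keep them bounded by the choice of branches.

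Put $d_\Delta=\Delta e^{-\Delta^2/2}$. Suppose $H=0$ and $|A-A^*|,|z-z^*|\le2\Delta^{-2}$. Solving $X'(\zeta_j)=0$ gives
$$\zeta-z=d_\Delta\bigl(v_\lambda+O(1/\Delta)\bigr),\qquad X(\zeta_j)-A_j=O(d_\Delta),\tag{23}$$
where $\lambda=A_2^*/A_1^*$ and $v_\lambda=(\lambda,-1/\lambda)$. On balls of half the radius, Cauchy's estimate bounds the Lipschitz constants of both left sides by $O(\Delta^2d_\Delta)$. For large $R$ all this persists when $\sqrt R\,H$ ranges over the unit ball.

Use the eight *controls*
$$\lambda\in\{\pm i,\ \pm2i,\ \pm(1+i),\ \pm2(1+i)\}.$$
Each is nonreal, so it determines a unique $A^*$ with $\mathrm{Re}\,A_1^*=\mathrm{Re}\,A_2^*=1$. The vectors $v_i$ and $v_{2i}$ span $(i\mathbb R)^2$. The real parts of $v_{1+i}$ and $v_{2+2i}$ are $(1,-\frac12)$ and $(2,-\frac14)$, which are independent. Also $v_{-\lambda}=-v_\lambda$. So there is $c_0>0$ such that each $\mathsf y\in\mathbb C^2=\mathbb R^4$ has a control with
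$$v_\lambda\cdot\mathsf y\le-c_0|\mathsf y|.\tag{24}$$

Prescribe symbols $\iota_n\in\mathbb Z/M$ and, for the moment, arbitrary controls $\lambda_n$, for $n\ge0$. Choose $l_j^n$ within $M$ of $R\,\mathrm{Im}A_j^*(\lambda_n)/2\pi$, with $l_1^n\equiv\iota_n\pmod M$. Set $X_n=0$ for $n<0$, and $H^0=0$. Replace the first equation in (22) by
$$\mathsf y^n=\sum_{0\le i<n}\bigl(\zeta(X_i)-z^i\bigr),\qquad z^n=z^*+\operatorname{pr}(\mathsf y^n),\tag{25}$$
where pr is the nearest-point projection onto the ball of radius $\Delta^{-2}$.

Add $A_j^n-X_n(\zeta_j)$ to both sides of (21). We obtain a fixed-point problem for
$$\mathsf x_n=\bigl(A^n-A^*(\lambda_n),\ \mathsf y^n,\ \sqrt R\,H^n\bigr),$$
on the set where the three components are bounded by $\Delta^{-2}$, $n$ and 1. By (23), the map preserves this set. In the metric $\sup_ne^{-\eta n}|\mathsf x_n-\tilde{\mathsf x}_n|$ its Lipschitz constant is $O(\Delta^2d_\Delta)$, once $R$ and $N$ are large. So it has a unique fixed point.

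Changing the controls at indices $\ge n$ changes the map, and hence the fixed point, by $O(e^{-\eta n})$ in this metric. By (25), it changes $\mathsf y^n$ by only $O(\Delta^2d_\Delta)$.

Now choose the controls inductively. Given $\lambda_0,\dots,\lambda_{n-1}$, continue them arbitrarily, and choose $\lambda_n$ by (24) for the resulting provisional $\mathsf y^n$. The final $\mathsf y^n$ differs from the provisional one by $O(\Delta^2d_\Delta)\ll\Delta^{-2}$. Whenever $|\mathsf y^n|\ge\Delta^{-2}/2$, Eq. (23) therefore gives
$$|\mathsf y^{n+1}|^2\le|\mathsf y^n|^2-c_0d_\Delta|\mathsf y^n|+Cd_\Delta^2<|\mathsf y^n|^2.$$
Every step is $O(d_\Delta)$, so $|\mathsf y^n|\le\Delta^{-2}$ for all $n$. The projection is never active, and (20) holds for all $n\ge0$.

For a two-sided symbol sequence, move the starting index to $-\infty$ and take a diagonal subsequence by Montel's theorem. Each pulse converges in $L^1\cap L^\infty(\mathbb R)$. The weighted Lipschitz bound lets us pass to the limit in $\mathcal E_n$. Thus every sequence $(\iota_n)_{n\in\mathbb Z}$ is realized by a solution of (19), and hence of (1).

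It remains to read the symbols from $u$. The logarithm in (21) has imaginary part less than $3\pi/4$ in modulus, so $X_n$ determines $l_1^n$ with a fixed margin. By normal families and the identity theorem, pulses with different symbols differ on $[-1,1]$ by an amount independent of $N$.

For pulse trains $I=o(1)$, so $U=Z+o(1)$. At $\xi=0$, the functions $g'$ and $g''$ equal $p$ and $p'$ up to $O(\varepsilon^2)$. Lemma 1 then gives
$$U=-\frac{\pi}{4\varepsilon^3}\bigl(u_x(L/4,t)+\varepsilon^2\bigr)-\frac{i}{\varepsilon^2}\,u(L/4,t)+o(1).\tag{26}$$

Let $\Sigma$ be the closure of all states $u(\cdot,nt_L)$, $n\in\mathbb Z$, of the solutions constructed. It is compact by parabolic regularity, and $f^{t_L}\Sigma=\Sigma$. The signal in (26) near $t=t_L$ depends continuously on the initial state, and it lies in one of $M$ sets at positive distance from each other. This defines a locally constant symbol on $\Sigma$. The itinerary map is continuous, intertwines $f^{t_L}$ with the shift, and is onto. This proves item 1.

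### D. Periodic orbits

Use single pulses $X_i=A^ib(\tau-z^i)+H^i$ with $A^i$ near 1. Space them by $T_*+\beta_1$, where $\beta_1$ is a small real unknown. The reduction to (20) and Laplace's formula hold as before, with the right side shifted by $\beta_1$. Hence
$$z^{i+1}=z^i+\mathsf d_i-\beta_1,\qquad \mathsf d_i=\zeta(X_i)-z^i=O(\|H^i\|).$$

Given $n\le n_0$ and a word $(l^0,\dots,l^{n-1})\in\{1,\dots,M\}^n$, impose
$$X_{i+n}(\tau)=\overline{X_i(\bar\tau)},\qquad l^{i+n}=-l^i,\qquad\mathrm{Re}\,z^0=0.$$
The symmetries in the Proposition make these conditions consistent with the equations. The positions close up exactly when
$$\beta_1=\frac1n\,\mathrm{Re}\sum_{0\le i<n}\mathsf d_i,\qquad\mathrm{Im}\,z^0=-\frac12\,\mathrm{Im}\sum_{0\le i<n}\mathsf d_i.$$

These formulas express $\beta_1$ and all the $z^i$ through the $\mathsf d_i$. Together with (21) and the equation for $H^{i+1}$, they define a map of $(A^i,z^i,\sqrt R\,H^i,\beta_1)$. It is a contraction for large $R$ and $N$. The dependence of $\mathcal E_i$ on $\beta_1$ is covered by the weighted bound, since pulse $j$ moves by $j\beta_1$ and carries the weight $e^{-\eta|j-i|}$.

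The fixed point gives a periodic solution of (1), of period $2nt_L(1+\beta_1/T_*)$. By (21) and (26), the orbit determines the sequence $(l^i)$ up to a shift. The pattern of $n$ positive labels followed by $n$ negative ones fixes both the prime period and the start of the word. Different words therefore give different orbits. This proves item 2 and completes the proof of the Theorem. ∎

## V. Summary

The features observed numerically in Ref. [3] have rigorous counterparts at every sufficiently large system size. There are topological horseshoes with an explicit approximate one-dimensional (complex) return map, and periodic orbits labeled by its branches. Dividing the alphabet into pairs gives as many disjoint binary horseshoes as desired. The full shift supplies orbits that jump among them in any order and with any residence times.

The result has limits. The size threshold is not explicit, so nothing is proved about $L=38.5$. The horseshoes lie close to the unstable flat state and do not describe typical turbulent motion. We prove a semiconjugacy, not uniform hyperbolicity, and at a given size we construct only finitely many periodic orbits. Our lower bound on the entropy does not grow with $L$; extensive growth would require many such fronts to evolve independently.
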